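\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title[Stability threshold for spherical MHD equilibria]{The sharp stability threshold for spherical equilibria of the axisymmetric magnetohydrodynamic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spherical magnetostatic equilibria confined by a uniform field form a family with one parameter $\kappa\ge0$, which includes Hill's vortex and Chandrasekhar's force-free field. We determine which of them are stable under axisymmetric perturbations of finite energy. The threshold is the first positive zero $\kappa_*=5.763\ldots$ of the spherical Bessel function $j_2$. For $\kappa<\kappa_*$ we prove orbital stability, uniformly in the viscosity, up to a small multiple of the resistive time, and hence for all time in the ideal limit. For $\kappa>\kappa_*$ we prove linear instability, and nonlinear instability for every positive viscosity and small resistivity.
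\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible magnetohydrodynamic (MHD) equations in $\R^3$,
\begin{equation}\label{mhd}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=B\cdot\nabla B+\nu\Delta u,\\
\partial_tB+u\cdot\nabla B=B\cdot\nabla u+\mu\Delta B,\\
\nabla\cdot u=\nabla\cdot B=0,
\end{cases}
\end{equation}
where $u$ is the velocity, $B$ the magnetic field, $p$ the total pressure, $\nu\ge0$ the viscosity and $\mu\ge0$ the resistivity. At infinity the fluid is at rest and the field is uniform. Using cylindrical coordinates $(r,\theta,z)$, we write $B=B_\infty+b$ with $B_\infty=-2e_z$, and put $\rho=\sqrt{r^2+z^2}$.

The linear stability of a static equilibrium of the ideal system $\nu=\mu=0$ is governed by the energy principle \cite{BFKK}. For nonlinear stability one tries to show that the equilibrium minimizes the energy under conserved constraints; see Woltjer \cite{Wol} and Holm et al.\ \cite{HMRW}. Faraco and Lindberg \cite{FL} proved that magnetic helicity survives the ideal limit of Leray--Hopf solutions, so that such constraints can be used without assuming global regularity.

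The classical localized equilibria are the magnetic counterparts of the spherical vortices of Hill \cite{Hill}, Hicks \cite{Hicks} and Moffatt \cite{Mof}. Let $j_n$ be the spherical Bessel functions. For $\kappa>0$ with $j_2(\kappa)\ne0$, set
\begin{equation}\label{V}
V_\kappa(\rho)=\begin{cases}\displaystyle\int_\rho^1\frac{3j_2(\kappa s)}{s\,j_2(\kappa)}\,ds,&\rho\le1,\\[2mm] \rho^{-3}-1,&\rho\ge1,\end{cases}
\qquad \alpha=\frac{3\kappa j_1(\kappa)}{j_2(\kappa)}.
\end{equation}
For $\kappa=0$ we take the limit: $V_0=\frac32(1-\rho^2)$ for $\rho\le1$, and $\alpha=15$. With $f_\kappa=V_\kappa1_{\{\rho<1\}}$, define
\[
B_\kappa=\curl(rV_\kappa e_\theta)+\kappa rf_\kappa e_\theta,\qquad b_\kappa=B_\kappa-B_\infty\in H^1\cap W^{1,\infty}.
\]
Then $\curl B_\kappa=(\kappa B_\kappa+\alpha re_\theta)1_{\{\rho<1\}}$, and
\begin{equation}\label{P}
B_\kappa\cdot\nabla B_\kappa=\nabla P,\qquad P=\tfrac12|B_\kappa|^2+\alpha r^2f_\kappa .
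\end{equation}
Thus $(0,B_\kappa)$ solves \eqref{mhd} with $\mu=0$, and its fluid pressure is $\alpha r^2f_\kappa$. The field $B_0$ is Hill's vortex, a standard model of a field-reversed configuration \cite{St}. At the first positive zero $\kappa=4.493\ldots$ of $j_1$ the fluid pressure is constant, and $B_\kappa$ is Chandrasekhar's force-free field \cite{Ch}. The excluded values $j_2(\kappa)=0$ correspond to Prendergast's fields \cite{Pre}, which have no background field and are not treated here.

Without symmetry these equilibria tilt; see \cite{RB} and Remark \ref{tilt}. The stability problem is therefore posed for axisymmetric perturbations, which may have swirl and a toroidal field. Abe \cite{Abe} solved it for Chandrasekhar's field, proving orbital stability for weak ideal limits of Leray--Hopf solutions. To our knowledge, the nonlinear problem has remained open for the other members of the family, including Hill's vortex. Choi's stability theorem for Hill's vortex \cite{Choi} concerns the Euler equations, whose invariants are different. We show that stability changes exactly once along the family, at
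\[
\kappa_*=5.763\ldots,\quad\text{the first positive zero of }j_2 .
\]

Let $X$ be the Hilbert space of pairs of axisymmetric divergence-free fields in $L^2(\R^3)$, and let
\[
d(u,b)=\inf_{s\in\R}\big\|\big(u,\,b-b_\kappa(\cdot-se_z)\big)\big\|.
\]

\begin{definition}
A weak solution $(u,b)$ of \eqref{mhd} on $[0,T_0)$, $T_0\le\infty$, is \emph{admissible} if it is weakly continuous with values in $X$, if $u\times b\in L^1_{loc}([0,T_0);L^2)$, and if for all $t<T_0$
\begin{equation}\label{energy}
\|(u,b)(t)\|^2+2\int_0^t\big(\nu\|\nabla u\|^2+\mu\|\nabla b\|^2\big)\le\|(u,b)(0)\|^2 .
\end{equation}
\end{definition}

For $\nu,\mu>0$, Leray's construction preserves axisymmetry and gives a global admissible solution for every datum in $X$; see \cite{ST,Abe}. In that case the condition on $u\times b$ follows from \eqref{energy} by interpolation. Axisymmetric $H^3$ solutions of the ideal system are also admissible.

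\begin{theorem}\label{stab}
Let $0\le\kappa<\kappa_*$. For every $\varepsilon>0$ there is $\delta>0$ such that, for all $\nu,\mu\ge0$, every admissible solution with $d(u(0),b(0))\le\delta$ satisfies
\[
d(u(t),b(t))\le\varepsilon\qquad\text{for all }t<T_0\text{ with }\mu t\le\delta .
\]
\end{theorem}

There is no restriction on time if $\mu=0$, nor for weak limits as $\mu\to0$; see Corollary \ref{limit}.

The proof is variational. We regard functions of $(r,z)$ as functions of $y=(y',z)\in\R^4\times\R$, with $r=|y'|$, and normalize Lebesgue measure on $\R^5$ so that $dy=r^2dx$ on such functions. Axisymmetric divergence-free fields $b\in L^2(\R^3)$ then correspond isometrically to pairs $(v,g)\in\dot H^1(\R^5)\times L^2(\R^5)$ depending only on $(r,z)$:
\begin{equation}\label{lift}
b=\curl(rve_\theta)+rge_\theta,\qquad \|b\|^2=\int\big(|\nabla v|^2+g^2\big)dy .
\end{equation}
Here $rve_\theta\in\dot H^1(\R^3)\subset L^6(\R^3)$ is divergence-free, and $\curl(rve_\theta)=r^{-1}\nabla(r^2v)\times e_\theta$. This transformation goes back to \cite{Ni,AF}; see also \cite{Abe,QZ}. The field $b_\kappa$ corresponds to $v_\kappa=V_\kappa+1$ and $g_\kappa=\kappa f_\kappa$, and
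\begin{equation}\label{GS}
-\Delta v_\kappa=(\kappa^2f_\kappa+\alpha)1_{\{\rho<1\}}\quad\text{in }\R^5 .
\end{equation}
We use two invariants of the ideal system,
\[
\mathcal M(b)=\int(v-1)_+\,dy,\qquad \mathcal H(b)=\int(v-1)_+\,g\,dy,
\]
and the functional $\mathcal G(b)=\|b\|^2-2\kappa\mathcal H(b)$.

\begin{theorem}\label{var}
Let $0\le\kappa<\kappa_*$, and let $b_n\in L^2$ be axisymmetric and divergence-free with $\mathcal M(b_n)\to\mathcal M(b_\kappa)$. Then $\liminf\mathcal G(b_n)\ge\mathcal G(b_\kappa)$. If $\mathcal G(b_n)\to\mathcal G(b_\kappa)$, then $d(0,b_n)\to0$.
\end{theorem}

The last theorem shows that the conclusion of Theorem \ref{stab} fails for every other member of the family.

\begin{theorem}\label{instab}
Let $\kappa>\kappa_*$ and $j_2(\kappa)\neq0$.

\emph{(i)} For $\mu=0$ and every $\nu\ge0$, the linearization of \eqref{mhd} at $(0,B_\kappa)$ has a solution whose norm in $X$ grows exponentially.

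\emph{(ii)} For every $\nu>0$ there are $\varepsilon_0,\delta_0,C>0$ and a unit vector $w_0\in X$ with the following property. If $0<\delta\le\delta_0$ and $0<\mu\le\delta^5$, then every global admissible solution with datum $(0,b_\kappa)+\delta w_0$ satisfies
\[
d(u(t),b(t))\ge\varepsilon_0\qquad\text{for some }t\le C\log(1/\delta).
\]
\end{theorem}

\begin{remark}
The generalized helicity $\mathcal H$ is the constraint used in \cite{Abe}, and our stability proof follows the scheme of that paper. The additional constraint $\mathcal M$ accounts for a pressure of either sign. Fraenkel \cite{Fr} earlier studied the uniqueness of spherical vortices with swirl by passing to $\R^5$. For $\nu=0$ and $\kappa>\kappa_*$ we prove only linear instability: viscosity is needed in \eqref{cubic} to control the flow of helicity between the cells of $B_\kappa$.
\end{remark}

Sections 2 and 3 treat the existence and uniqueness of minimizers and prove Theorem \ref{var}. Theorem \ref{stab} is proved in Section 4, and the two parts of Theorem \ref{instab} in Sections 5 and 6.

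Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^3)$, $\dot H^1=\dot H^1(\R^5)\subset L^{10/3}(\R^5)$, and $a_\pm=\max\{\pm a,0\}$. Unnumbered constants $C$ may vary between occurrences.

\section{Existence of minimizers}

In this section and the next, $0\le\kappa<\kappa_*$. Then $v_\kappa$ is strictly decreasing in $\rho$, and $f_\kappa=(v_\kappa-1)_+$. For $h\in\dot H^1$, with no symmetry assumed, put
\[
D(h)=\int|\nabla h|^2dy,\qquad M(h)=\int(h-1)_+dy,\qquad N(h)=\int(h-1)_+^2dy,
\]
and
\[
\mathcal E=D-\kappa^2N,\qquad M_\kappa=M(v_\kappa),\qquad I=\inf\{\mathcal E(h):M(h)=M_\kappa\}.
\]

\begin{lemma}\label{basic}
We have
\[
|\{h>1\}|+M(h)\le CD(h)^{5/3},\qquad N(h)\le CD(h)^{5/7}M(h)^{4/7}.
\]
In particular $I>-\infty$. The map $h\mapsto(h-1)_+$ is Lipschitz from bounded subsets of $\dot H^1$ to $L^1\cap L^2$.
\end{lemma}

\begin{proof}
The first estimate follows from Sobolev's inequality, and the second is Nash's inequality for $(h-1)_+$. The difference $(h-1)_+-(k-1)_+$ is bounded in modulus by $|h-k|$ and vanishes outside $\{h>1\}\cup\{k>1\}$. H\"older's inequality gives the last assertion.
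\end{proof}

\begin{lemma}\label{scale}
If $h\in\dot H^1$ and $\lambda=M(h)/M_\kappa$, then
\begin{equation}\label{sc}
\mathcal E(h)\ge\lambda I+(1-\lambda^{2/5})D(h).
\end{equation}
\end{lemma}

\begin{proof}
If $\lambda=0$, then $N(h)=0$ and equality holds. Otherwise $h(\lambda^{1/5}\cdot)$ satisfies the constraint, so $I\le\lambda^{-3/5}D(h)-\lambda^{-1}\kappa^2N(h)$. This is \eqref{sc}.
\end{proof}

\begin{lemma}\label{compact}
Suppose that $M(h_n)\to M_\kappa$ and $\limsup\mathcal E(h_n)\le I$. After translations in $\R^5$, a subsequence of $h_n$ converges in $\dot H^1$ to a minimizer.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}, $h_n$ is bounded in $\dot H^1$. The functions $(h_n-1)_+$ are bounded in $H^1$ and vanish outside sets of bounded measure. Their integrals tend to $M_\kappa>0$, so their $L^3$ norms stay away from zero. By Lions' lemma \cite[Lemma I.1]{Lions}, such a sequence has a nonzero weak limit after translations and extraction. We may thus assume that $h_n\to h$ weakly and almost everywhere, with $M(h)>0$.

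Put $k_n=h_n-h$ and
\[
e_n=(h_n-1)_+-(h-1)_+-(k_n-1)_+ .
\]
Then $|e_n|\le2|h|$ and $e_n\to0$ almost everywhere, so $e_n\to0$ in $L^{10/3}$. Since $e_n$ vanishes outside a set of bounded measure, $e_n\to0$ in $L^1\cap L^2$. Also $(k_n-1)_+\rightharpoonup0$ in $L^2$. Therefore
\[
M(h_n)=M(h)+M(k_n)+o(1),\qquad\mathcal E(h_n)=\mathcal E(h)+\mathcal E(k_n)+o(1).
\]
Let $\lambda=M(h)/M_\kappa\in(0,1]$. Applying \eqref{sc} to $h$ and to $k_n$ gives
\[
I\ge I+(1-\lambda^{2/5})D(h)+\big(1-(1-\lambda)^{2/5}\big)\limsup D(k_n).
\]
Hence $\lambda=1$ and $D(k_n)\to0$.
\end{proof}

\section{Uniqueness of minimizers}

\begin{lemma}\label{EL}
Every minimizer $h$ is nonnegative, is of class $C^1$, tends to zero at infinity, and satisfies, for some $\alpha'\in\R$,
\begin{equation}\label{el}
-\Delta h=\big(\kappa^2(h-1)+\alpha'\big)1_{\{h>1\}}.
\end{equation}
\end{lemma}

\begin{proof}
Comparison with $h_+$ shows that $h\ge0$. For $\varphi\in C_c^\infty(\R^5)$, the right derivative of $M(h+t\varphi)$ at $t=0$ is $\int_{\{h>1\}}\varphi+\int_{\{h=1\}}\varphi_+$. Inequality \eqref{sc} holds for $h+t\varphi$, with equality at $t=0$. Differentiating it, and setting $2\alpha'=(I-\frac25D(h))/M_\kappa$, we get
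\[
\int\nabla h\cdot\nabla\varphi-\int_{\{h>1\}}\big(\kappa^2(h-1)+\alpha'\big)\varphi\ge\alpha'\int_{\{h=1\}}\varphi_+ .
\]
Using both $\varphi$ and $-\varphi$, we find that \eqref{el} holds up to a bounded function vanishing outside $\{h=1\}$. Thus $h\in H^2_{loc}$, so $\Delta h=0$ almost everywhere on $\{h=1\}$, and \eqref{el} follows. Since $|\Delta h|\le Ch$, interior elliptic estimates give $h\in C^1$ and bound $h(y)$ by the $L^{10/3}$ norm of $h$ on the unit ball about $y$. This proves the decay.
\end{proof}

Let $F^*$ denote the symmetric decreasing rearrangement of $F$. We use the theorem of Brothers and Ziemer \cite{BZ}: if $0\le F\in H^1$ has compact support, $D(F)=D(F^*)$, and $\{\nabla F^*=0\}\cap\{0<F^*<\sup F\}$ has measure zero, then $F$ is a translate of $F^*$.

\begin{lemma}\label{unique}
The minimizers are exactly the translates of $v_\kappa$ in $\R^5$.
\end{lemma}

\begin{proof}
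Let $h$ be a minimizer. By the P\'olya--Szeg\H{o} inequality, $H=h^*$ is also a minimizer, and $D(H)=D(h)$. Write $\{H>1\}=\{\rho<R\}$, where $0<R<\infty$. By Lemma \ref{EL}, $H=(R/\rho)^3$ for $\rho\ge R$, and $H'(R)=-3/R$.

Suppose $\kappa>0$. The regular radial solutions of $-\Delta\sigma=\sigma$ in $\R^5$ are the multiples of
\begin{equation}\label{sigma}
\sigma(s)=j_1(s)/s,\qquad\text{for which}\quad\sigma'(s)=-j_2(s)/s.
\end{equation}
Hence $j_2(\kappa R)\ne0$ and
\[
H'(\rho)=-\frac{3j_2(\kappa\rho)}{\rho\,j_2(\kappa R)},\qquad 0<\rho<R.
\]
Since $H$ is nonincreasing and $j_2$ changes sign at $\kappa_*$, we have $\kappa R<\kappa_*$. Let $c_0=|\{\rho<1\}|$. Using $(s^4j_3)'=s^4j_2$, we find
\[
M(H)=-c_0\int_0^R\rho^5H'\,d\rho=\frac{3c_0R^4}{\kappa}\,\frac{j_3(\kappa R)}{j_2(\kappa R)}=6c_0R^5\sum_{i\ge1}\frac1{s_i^2-\kappa^2R^2}.
\]
Here $s_1=\kappa_*<s_2<\cdots$ are the positive zeros of $j_2$, and the last step is the partial fraction expansion in \cite[\S15.41]{Wat}. The right side is strictly increasing on $(0,\kappa_*/\kappa)$ and equals $M_\kappa$ at $R=1$. Thus $R=1$ and $H=v_\kappa$. If $\kappa=0$, then $H'=-3\rho/R^2$ and $M(H)=3c_0R^5/7$, with the same conclusion.

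The P\'olya--Szeg\H{o} inequality applies separately to $(h-t)_+$ and $\min\{h,t\}$, so it is an equality for both. For $0<t<1$, the Brothers--Ziemer theorem shows that $(h-t)_+$ is a translate of $(v_\kappa-t)_+$. Its center is the maximum point of $h$, which does not depend on $t$. Letting $t\to0$ shows that $h$ is a translate of $v_\kappa$. A minimizer exists by Lemma \ref{compact}, so every translate is one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{var}]
By \eqref{lift},
\[
\mathcal G(b)=\mathcal E(v)+\int\big(g-\kappa(v-1)_+\big)^2dy,
\]
and $\mathcal G(b_\kappa)=I$ by Lemma \ref{unique}. Lemma \ref{compact} implies $\liminf\mathcal E(v_n)\ge I$, which gives the first assertion.

Suppose that $\mathcal G(b_n)\to I$. Then $g_n-\kappa(v_n-1)_+\to0$ in $L^2$, and $v_n-v_\kappa(\cdot-y_n)\to0$ in $\dot H^1$ for some $y_n=(y_n',s_n)$. Since $v_n$ is even in $y'$, the translates of $v_\kappa$ by $(y_n',s_n)$ and $(-y_n',s_n)$ approach each other. This forces $y_n'\to0$. By Lemma \ref{basic} and \eqref{lift}, $\|b_n-b_\kappa(\cdot-s_ne_z)\|\to0$.
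\end{proof}

\section{Orbital stability}

We derive the balance laws for $\mathcal M$ and $\mathcal H$ in a localized form that will also serve in Section 6. Let $\vartheta\in C_c^\infty(\R^3)$ be radial with $0\le\vartheta\le1$. For an admissible solution, set
\begin{equation}\label{f}
V=v-1,\qquad f=V_+-\vartheta V_-,\qquad\chi=1_{\{V>0\}}+\vartheta1_{\{V\le0\}},
\end{equation}
and let $J=\curl b$ and $E=B\times u+\mu J$. Terms containing $\mu J$ are absent when $\mu=0$.

\begin{lemma}\label{balance}
The integrals $\int f\,dy$ and $\int fg\,dy$ are locally absolutely continuous in time, and
\begin{align}
\frac d{dt}\int f\,dy&=-\mu\int\chi\,rJ_\theta\,dx-\int r^2V_-\,u\cdot\nabla\vartheta\,dx,\label{b1}\\
\frac d{dt}\int fg\,dy&=-\mu\int\chi\,J\cdot B\,dx+\int rV_-(\nabla\vartheta\times e_\theta)\cdot E\,dx.\label{b2}
\end{align}
The integrals over $[0,t]$ of all terms containing $\mu J$ are at most $C\sqrt{\mu t}$ in modulus, where $C$ depends only on $\vartheta$ and a bound for the initial energy.
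\end{lemma}

\begin{proof}
Let $\Psi=r^2V$. The poloidal part of $B$ is $B^P=r^{-1}\nabla\Psi\times e_\theta$. The chain rule gives
\begin{equation}\label{chain}
\nabla(r^2f)=\chi\nabla\Psi-r^2V_-\nabla\vartheta,\qquad
\curl(rfe_\theta)=\chi B^P-rV_-\nabla\vartheta\times e_\theta .
\end{equation}
In particular $\|1_{\{V>0\}}B^P\|^2=D(V_+)\le\|b\|^2$. By this and Lemma \ref{basic}, the norms $\|\chi r\|$, $\|\chi B\|$, $\|rf\|$ and $\|rV_-\nabla\vartheta\|$ are bounded in terms of the energy. The last assertion follows, since \eqref{energy} gives $\mu\int_0^t\|J\|\le C\sqrt{\mu t}$.

The induction equation reads $\partial_tb=-\curl E$, with $E\in L^1_{loc}([0,T_0);L^2)$. Its poloidal part says that
\[
\Big(rv(t)-rv(0)+\int_0^tE_\theta\Big)e_\theta\in L^6+L^2
\]
is curl-free. This field is also divergence-free, so it vanishes. Thus $r\partial_tv=-E_\theta$ and $r\partial_tf=-\chi E_\theta$ in $L^1_{loc}([0,T_0);L^2(\R^3))$. Since $rE_\theta=u\cdot\nabla\Psi+\mu rJ_\theta$, we obtain \eqref{b1} from \eqref{chain}, provided that $\int u\cdot\nabla(r^2f)\,dx=0$ for almost every time. The integrand is integrable because $\chi r$ and $B\times u$ belong to $L^2$. Inserting a cutoff at radius $R$ and integrating by parts leaves an error at most $C\|rf\|\,\|u\|_{L^2(\rho>R)}$, which tends to zero.

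For \eqref{b2}, put $A=rfe_\theta$, so that $\int fg\,dy=\langle A,b\rangle$. If $b^\epsilon,E^\epsilon$ are spatial mollifications, then
\[
\frac d{dt}\langle A,b^\epsilon\rangle=\langle\partial_tA,b^\epsilon\rangle-\langle\curl A,E^\epsilon\rangle .
\]
The fields $b$ and $\curl A$ are bounded in $L^2$, while $\partial_tA$ and $E$ lie in $L^1_{loc}([0,T_0);L^2)$. We may therefore let $\epsilon\to0$ in the integrated identity. By \eqref{chain}, the right side becomes
\[
-\int\chi\,E\cdot B\,dx+\int rV_-(\nabla\vartheta\times e_\theta)\cdot E\,dx,
\]
and $E\cdot B=\mu J\cdot B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
If the theorem fails, there are $\varepsilon>0$, admissible solutions $(u_n,b_n)$ and times $t_n$ such that
\[
d(u_n(0),b_n(0))\to0,\qquad\mu_nt_n\to0,\qquad d(u_n(t_n),b_n(t_n))>\varepsilon.
\]
After axial translations, the data converge to $(0,b_\kappa)$. Lemma \ref{basic} and Lemma \ref{balance} with $\vartheta=0$ give $\mathcal M(b_n(t_n))\to\mathcal M(b_\kappa)$ and $\mathcal H(b_n(t_n))\to\mathcal H(b_\kappa)$. By \eqref{energy},
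\[
\limsup\big(\|u_n(t_n)\|^2+\mathcal G(b_n(t_n))\big)\le\mathcal G(b_\kappa).
\]
Theorem \ref{var} now yields $u_n(t_n)\to0$ and $d(0,b_n(t_n))\to0$, a contradiction.
\end{proof}

\begin{corollary}\label{limit}
Let $0\le\kappa<\kappa_*$, let $\varepsilon>0$ be small, and take $\delta$ from Theorem \ref{stab}. Let $(u,b)$ be a weak-$*$ limit in $L^\infty(0,\infty;X)$ of admissible solutions with bounded viscosities, resistivities $\mu_n\to0$, and a common datum with $d(u(0),b(0))\le\delta$. Then $(u,b)$ has a weakly continuous representative, and $d(u(t),b(t))\le\varepsilon$ for all $t\ge0$.
\end{corollary}

\begin{proof}
By the equations and \eqref{energy}, the pairings of $(u_n,b_n)$ with a divergence-free test field and all its translates are uniformly Lipschitz in time. A subsequence therefore converges weakly at every time to a weakly continuous limit.

Fix $T$. For large $n$ and $t\le T$, choose $s_n(t)$ attaining $d(u_n(t),b_n(t))\le\varepsilon$, with $s_n(0)$ independent of $n$. Take a divergence-free test field $\zeta$ with $\|\zeta\|=1$ and $\langle b_\kappa,\zeta\rangle\ge4\varepsilon$. Then $\langle b_n(t'),\zeta(\cdot-s_n(t)e_z)\rangle\ge2\varepsilon$ for $|t'-t|\le\tau$, with $\tau>0$ independent of $n$ and $t$. Hence
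\[
\langle b_\kappa(\cdot-s_n(t')e_z),\zeta(\cdot-s_n(t)e_z)\rangle\ge\varepsilon,
\]
which bounds $|s_n(t')-s_n(t)|$. Thus $s_n(t)$ is bounded on $[0,T]$, and weak lower semicontinuity gives the result.
\end{proof}

\section{Linear instability}

From now on $\kappa>\kappa_*$ and $j_2(\kappa)\neq0$. In this section $B$ stands for $B_\kappa$. The linearized system for $w=(u,\beta)$, where $\beta=b-b_\kappa$ and $\mu=0$, is
\begin{equation}\label{lin}
\partial_tu+\nabla q=B\cdot\nabla\beta+\beta\cdot\nabla B+\nu\Delta u,\qquad
\partial_t\beta=B\cdot\nabla u-u\cdot\nabla B .
\end{equation}
The field $B$ is continuous, smooth up to the unit sphere from each side, and tangent to that sphere. Hence $\nabla P=B\cdot\nabla B$ is continuous across it, and $\nabla^2P$ is bounded. Also $\nabla^2P\to0$ at infinity. If $\xi$ is divergence-free and $\beta=B\cdot\nabla\xi-\xi\cdot\nabla B$, then
\begin{equation}\label{force}
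B\cdot\nabla\beta+\beta\cdot\nabla B=(B\cdot\nabla)^2\xi-(\nabla^2P)\xi
\end{equation}
in distributions. For smooth $\xi$ this follows from the Leibniz rule after mollifying $B$. It extends to all $\xi$ with $\xi,B\cdot\nabla\xi\in L^2$, since by Friedrichs' commutator lemma the mollifications of $\xi$ converge in the norm $\|\xi\|+\|B\cdot\nabla\xi\|$. On such divergence-free fields we define the form of the energy principle,
\[
\mathcal W(\xi,\eta)=\int\big((B\cdot\nabla\xi)\cdot(B\cdot\nabla\eta)+\eta\cdot(\nabla^2P)\xi\big)dx .
\]

To find a negative direction we join two neutral displacements, in the spirit of Newcomb's conjugate point argument \cite{New}. An inner ball undergoes a rigid screw motion, while the surrounding shell slides along the field lines.

\begin{lemma}\label{neg}
There is an axisymmetric divergence-free $\xi\in C_c^\infty$ with $\mathcal W(\xi,\xi)<0$.
\end{lemma}

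\begin{proof}
Let $\rho_*=\kappa_*/\kappa<1$, $\Sigma=\{\rho=\rho_*\}$ and $c=V_\kappa(\rho_*)$. By \eqref{V}, $V_\kappa'(\rho_*)=0$ and $V_\kappa''(\rho_*)\ne0$. Moreover $c=3(\sigma(\kappa_*)-\sigma(\kappa))/j_2(\kappa)$, with $\sigma$ from \eqref{sigma}. Since $(\sigma^2+\sigma'^2)'=-8\sigma'^2/s$ and $\sigma'(\kappa_*)=0$, we have $|\sigma(\kappa)|<|\sigma(\kappa_*)|$. Thus $c\ne0$.

In the unit ball,
\[
B=V_\kappa\,(2e_z+\kappa re_\theta)+\rho^{-1}V_\kappa'\,\tau,\qquad\tau=r^2e_z-rze_r,
\]
and $\tau$ is tangent to the spheres about the origin. On $\Sigma$ we therefore have
\begin{equation}\label{onS}
B=K:=c\,(2e_z+\kappa\,e_z\times x),\qquad
\partial_zB=\rho_*^{-2}V_\kappa''(\rho_*)\,z\tau,\qquad\partial_zP=B\cdot\partial_zB .
\end{equation}
Define $\xi_0=K$ for $\rho<\rho_*$, $\xi_0=B$ for $\rho_*<\rho<1$, and $\xi_0=0$ for $\rho>1$. This field is continuous across $\Sigma$, and $B$ is tangent to the unit sphere. Hence $\xi_0$ is divergence-free and $B\cdot\nabla\xi_0\in L^2$.

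For any field $K=a+\omega\times x$ with constant $a,\omega$, \eqref{P} gives $(B\cdot\nabla)^2K=\omega\times\nabla P$. Consequently
\begin{equation}\label{kill}
-(B\cdot\nabla)^2K+(\nabla^2P)K=\nabla(K\cdot\nabla P).
\end{equation}
Also $-(B\cdot\nabla)^2B+(\nabla^2P)B=0$, by \eqref{P}. Let $\eta$ be a smooth divergence-free test field or $\xi_0$ itself, and let $n=x/\rho$. Integrating by parts in the inner ball and in the shell, we get
\[
\mathcal W(\xi_0,\eta)=\int_\Sigma\Big((K\cdot\nabla P)(\eta\cdot n)+(B\cdot n)(B\cdot\nabla K-K\cdot\nabla B)\cdot\eta\Big)dS .
\]
Axisymmetry gives $K\cdot\nabla P=2c\,\partial_zP$ and $K\cdot\nabla B-B\cdot\nabla K=2c\,\partial_zB$. By \eqref{onS},
\[
\mathcal W(\xi_0,\eta)=2c\int_\Sigma\Big((B\cdot\partial_zB)(\eta\cdot n)-(B\cdot n)(\eta\cdot\partial_zB)\Big)dS .
\]
In particular $\mathcal W(\xi_0,\xi_0)=0$. Now take $\eta=\curl(rh(\rho)e_\theta)$, where $h\in C_c^\infty(0,1)$, $h(\rho_*)=0$ and $h'(\rho_*)=\rho_*$. Then $\eta=\tau$ on $\Sigma$, and
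\[
\mathcal W(\xi_0,\eta)=-4c^2\rho_*^{-3}V_\kappa''(\rho_*)\int_\Sigma z^2|\tau|^2dS\ne0 .
\]
Thus $\mathcal W$ is negative at $\xi_0+t\eta$ for small $t$ of the appropriate sign. Mollification with a radial kernel finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab} \emph{(i)}]
Let $\nu=0$. The form $\mathcal W$ is closed and bounded below on the axisymmetric divergence-free fields in $L^2$. By Lemma \ref{neg}, its self-adjoint operator $L$ has a nonzero spectral subspace for some interval $[-C,-\lambda^2]$, $\lambda>0$. For $\xi_1\ne0$ in this subspace, let $\xi(t)=e^{t\sqrt{-L}}\xi_1$. By \eqref{force}, $u=\partial_t\xi$ and $\beta=B\cdot\nabla\xi-\xi\cdot\nabla B$ solve \eqref{lin}, and $\|u(t)\|\ge\lambda e^{\lambda t}\|\xi_1\|$.

For $\nu>0$ we use the device of Guo and Tice \cite{GT}. On axisymmetric divergence-free fields in $H^1$, put
\[
Q_\lambda(\xi)=\lambda^2\|\xi\|^2+\lambda\nu\|\nabla\xi\|^2+\mathcal W(\xi,\xi).
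\]
Let $\Lambda$ be the supremum of those $\lambda>0$ for which $Q_\lambda$ takes a negative value. Then $0<\Lambda<\infty$ and $Q_\Lambda\ge0$. Take $\lambda_n\uparrow\Lambda$ and $\xi_n$ with $\|\xi_n\|_{H^1}=1$ and $Q_{\lambda_n}(\xi_n)<0$. The integrals $\int\xi_n\cdot(\nabla^2P)\xi_n$ are bounded above by a negative constant, and this quadratic form is weakly continuous on $H^1$. A weak limit $\xi$ is therefore nonzero, and $Q_\Lambda(\xi)=0$ by lower semicontinuity. Its Euler--Lagrange equation and \eqref{force} show that
\begin{equation}\label{mode}
e^{\Lambda t}\big(\Lambda\xi,\ B\cdot\nabla\xi-\xi\cdot\nabla B\big)
\end{equation}
solves \eqref{lin}.
\end{proof}

\begin{remark}\label{tilt}
The same argument recovers the tilt instability of \cite{RB}, for every member of the family. Take $\xi_0=(e_1\times x)1_{\{\rho<1\}}$. Since $P=\frac92r^2$ on the unit sphere, \eqref{kill} gives $\mathcal W(\xi_0,\eta)=-9\int_{\{\rho=1\}}x_2x_3\,\eta\cdot n\,dS$. This vanishes for $\eta=\xi_0$, but not if $\eta=\nabla(x_2x_3)$ near the unit ball. Hence $\mathcal W$ has a negative direction once axisymmetry is dropped.
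\end{remark}

\section{Nonlinear instability}

Fix $\nu>0$; constants may now depend on $\kappa$ and $\nu$. For an admissible solution write $w=(u,\beta)=(u,b-b_\kappa)$, $v=v_\kappa+\phi$ and $g=g_\kappa+\gamma$. No higher norms of $w$ are available to control the nonlinearity. Instead we bound $\|w\|$ by the seminorm
\[
|w|_*=\Big(\int_{\{\rho<2\}}\phi^2dy\Big)^{1/2}+|\langle\beta,b_\kappa\rangle| .
\]
It satisfies $|w|_*\le C_*\|w\|$. By Rellich's theorem it is \emph{compact}: $w_n\rightharpoonup0$ implies $|w_n|_*\to0$. In particular $|w(t)|_*$ is continuous in time.

\begin{lemma}\label{apriori}
There are $\varepsilon_*>0$ and $C_0\ge1$ such that, if $\|w(0)\|\le\varepsilon_*$ and $|w|_*\le\varepsilon_*$ on $[0,t]$, then $\|w\|\le1$ on $[0,t]$ and
\begin{equation}\label{ap}
\|w(t)\|^2+\nu\int_0^t\|\nabla u\|^2\le C_0^2\Big(|w(t)|_*^2+\|w(0)\|^2+\int_0^t\|w\|^{8/3}+\sqrt{\mu t}\Big).
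\end{equation}
\end{lemma}

\begin{proof}
By \eqref{energy}, $\|w\|^2+2\langle\beta,b_\kappa\rangle$ does not exceed its initial value. Thus $\|w\|^2\le C\varepsilon_*\le1$ on $[0,t]$ if $\varepsilon_*$ is small.

Since $V_\kappa'(1)=-3$, we can choose $0<\rho_1<\rho_2<1$ with $V_\kappa>0$ on $[\rho_1,1)$. In \eqref{f} take $\vartheta=1$ for $\rho\le\rho_1$ and $\vartheta=0$ for $\rho\ge\rho_2$. Then $f=f_\kappa$ when $w=0$. Define
\[
\mathcal F(w)=\|u\|^2+\|b\|^2-2\alpha\int f\,dy-2\kappa\int fg\,dy .
\]

\emph{Step 1. Expansion of $\mathcal F$.} Put $e=f-f_\kappa-\phi1_{\{\rho<1\}}$. By \eqref{GS} and $g_\kappa=\kappa f_\kappa$, the linear terms cancel and
\[
\mathcal F(w)-\mathcal F(0)=\|w\|^2-2\int(\alpha+\kappa^2f_\kappa)e\,dy-2\kappa\int(f-f_\kappa)\gamma\,dy .
\]
We have $|f-f_\kappa|\le|\phi|$ everywhere, $e=0$ for $\rho\le\rho_1$, and $0\le e\le(|\phi|-|V_\kappa|)_+$ for $\rho\ge\rho_1$. For $\rho\ge2$ we have $|V_\kappa|\ge7/8$, so both $e$ and $(f-f_\kappa)^2=e^2$ are at most $C|\phi|^{10/3}$. On $[\rho_1,2]$ we have $|\rho-1|\le C|V_\kappa|$. Along almost every ray, therefore,
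\[
\int_{\rho_1}^2e\,d\rho\le C\sup_{[\rho_1,2]}\phi^2\le C\int_{\rho_1}^2\big(\phi^2+|\phi||\partial_\rho\phi|\big)d\rho .
\]
Integrating over the rays and using Sobolev's inequality, we obtain
\begin{equation}\label{exp}
\big|\mathcal F(w)-\mathcal F(0)-\|w\|^2\big|\le C|w|_*\|w\|+C\|w\|^{8/3}.
\end{equation}

\emph{Step 2. Evolution of $\mathcal F$.} Let $Z=rV_-|\nabla\vartheta|$. On the support of $\nabla\vartheta$, the function $V_\kappa$ has a positive lower bound. Hence $V_-\le|\phi|$ and $V_-^2\le C|\phi|^{10/3}$ there. It follows that
\[
\|Z\|\le C\|w\|^{5/3},\qquad\|Z\|_{L^6(\R^3)}\le C\|w\|,\qquad\|Z\|_{L^3(\R^3)}\le C\|w\|^{4/3}.
\]
The terms of \eqref{b1} and \eqref{b2} that do not contain $\mu J$ contribute to the rate of change of $\mathcal F$ at most
\begin{equation}\label{cubic}
C\int Z|u|(1+|\beta|)\,dx\le C\|w\|^{8/3}+C\|w\|^{7/3}\|\nabla u\|\le C\|w\|^{8/3}+\nu\|\nabla u\|^2 .
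\end{equation}
Lemma \ref{balance} and \eqref{energy} now give
\[
\mathcal F(w(t))+\nu\int_0^t\|\nabla u\|^2\le\mathcal F(w(0))+C\int_0^t\|w\|^{8/3}+C\sqrt{\mu t}.
\]
Apply \eqref{exp} at times $0$ and $t$. Young's inequality and the smallness of $\|w(t)\|$ yield \eqref{ap}.
\end{proof}

For each datum in $X$, \eqref{lin} has a unique solution with $w\in L^\infty_{loc}([0,\infty);X)$ and $\nabla u\in L^2_{loc}([0,\infty);L^2)$. Indeed, in this class $\partial_tu\in L^2_{loc}H^{-1}$ and $\partial_t\beta\in L^2_{loc}L^2$. This justifies the estimate $\frac d{dt}\|w\|^2+2\nu\|\nabla u\|^2\le C\|w\|^2$, which also gives existence by Galerkin approximation. We denote the resulting strongly continuous semigroup by $S(t)$.

\begin{lemma}\label{linear}
Let $T>0$. Let $w_n$ come from global admissible solutions with resistivities $\mu_n$, and let $t_n\ge0$ and $0<a_n\to0$ satisfy
\[
\|w_n(0)\|\le a_n,\quad\sup_{[0,t_n]}\|w_n\|=O(a_n),\quad\int_0^{t_n}\|w_n\|^{8/3}=o(a_n^2),\quad\mu_n(1+t_n)=o(a_n^4).
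\]
Then there are a subsequence and $\bar w\in X$ such that, whenever $s_n\to s$ in $[0,T]$,
\[
\frac{w_n(t_n+s_n)}{a_n}\rightharpoonup S(s)\bar w,\qquad
\limsup\frac{\|w_n(t_n+s_n)\|}{a_n}\le C_0\big(|S(s)\bar w|_*+1\big).
\]
\end{lemma}

\begin{proof}
For $\zeta\in X\cap C_c^\infty$, the weak form of the equation for $w_n$ differs from that of \eqref{lin} by terms bounded by $C_\zeta(\|w_n\|^2+\mu_n)$. In particular
\begin{equation}\label{weak}
\Big|\frac d{dt}\langle w_n,\zeta\rangle\Big|\le C_\zeta\big(\|w_n\|+\mu_n\big).
\end{equation}
By compactness, there are finitely many such $\zeta_i$ with $C_0|w|_*\le\frac12\|w\|+\sum_i|\langle w,\zeta_i\rangle|$ for all $w\in X$. Insert this and \eqref{weak} into \eqref{ap}. As long as $t\in[t_n,t_n+T]$ and $|w_n|_*\le\varepsilon_*$ on $[0,t]$, we get
\[
\|w_n(t)\|^2+\nu\int_0^t\|\nabla u_n\|^2\le Ca_n^2+C\int_{t_n}^t\|w_n\|^2 .
\]
By Gronwall's inequality, the left side is $O(a_n^2)$. Since $|w_n|_*$ is continuous, this bound holds up to $t_n+T$ for large $n$.

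By \eqref{weak} and the Arzel\`a--Ascoli theorem, a subsequence of $w_n(t_n+\cdot)/a_n$ converges weakly in $X$, uniformly on $[0,T]$. The limit solves \eqref{lin} in the uniqueness class, so it has the form $S(\cdot)\bar w$. The last assertion follows by dividing \eqref{ap} by $a_n^2$ and using the compactness of $|\cdot|_*$.
\end{proof}

\begin{lemma}\label{split}
There are a nonzero projection $\Pi$ of finite rank commuting with $S(t)$, and constants $1<r_2<r_1$ and $C_1$, such that for $0\le t\le T$ and $w\in X$,
\begin{equation}\label{gap}
\|S(t)\Pi w\|\le C_1r_1^{t-T}\|S(T)\Pi w\|,\qquad\|S(t)(1-\Pi)w\|\le C_1r_2^t\|w\| .
\end{equation}
Moreover $\Pi(0,\partial_zb_\kappa)=0$.
\end{lemma}

\begin{proof}
For a unit vector $w$, apply Lemma \ref{linear} with $t_n=0$, $w_n(0)=a_nw$ and $\mu_n=a_n^5$. By homogeneity this gives
\[
\|S(t)w\|\le C_0\big(|S(t)w|_*+\|w\|\big)\qquad\text{for all }t\ge0,\ w\in X.
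\]
We deduce a bound on the essential spectrum, as in \cite{Hen}. For each integer $k\ge1$, the seminorm $|S(k)w|_*$ is compact, so it is at most $\|w\|$ on a closed subspace of finite codimension. Thus $S(1)^k$ lies within $2C_0$ of an operator of finite rank, and the essential spectral radius of $S(1)$ is at most $1$. Its spectrum outside the closed unit disk therefore consists of isolated eigenvalues of finite algebraic multiplicity. By \eqref{mode}, $e^\Lambda$ is one of them.

Choose $1<r_2<r_1<e^\Lambda$ so that the annulus $r_2\le|\lambda|\le r_1$ contains no spectrum. Let $\Pi$ be the Riesz projection for $|\lambda|>r_1$; it is real and commutes with $S(t)$. The spectral radius formula gives \eqref{gap}. Finally, differentiating \eqref{P} in $z$ shows that $(0,\partial_zb_\kappa)$ is fixed by $S(t)$. Hence $\Pi$ annihilates it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab} \emph{(ii)}]
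Set $K_0=C_0(2C_1C_*+1)$. Choose $T$ with $r_1^T\ge C_1\max\{3,K_0r_2^T\}$, and put $K_1=\|S(T)\|+1$. Let $w_0$ be a unit vector in the range of $\Pi$. Consider a global admissible solution with $w(0)=\delta w_0$ and $\mu\le\delta^5$, and set $a_k=\|\Pi w(kT)\|$. We say that $(H_k)$ holds if
\[
\sup_{[0,iT]}\|w\|\le K_0a_i\quad(0\le i\le k),\qquad 2a_{i-1}\le a_i\le K_1a_{i-1}\quad(1\le i\le k).
\]
Clearly $(H_0)$ holds, with $a_0=\delta$.

\emph{Step 1. Growth.} We claim that there is $\varepsilon_1>0$, independent of $\delta,\mu,k$ and the solution, such that $(H_k)$ and $a_k\le\varepsilon_1$ imply $(H_{k+1})$. Otherwise there is a sequence of counterexamples, whose index we suppress, with $a_k\to0$. By $(H_k)$,
\[
\delta\le2^{-k}a_k,\qquad\int_0^{kT}\|w\|^{8/3}\le Ca_k^{8/3},\qquad\mu(1+kT)\le Ca_k^5 .
\]
Lemma \ref{linear} applies at the times $kT$, with normalization $a_k$. The limit satisfies $\|\bar w\|\le K_0$. Since $\Pi$ has finite rank, $\|\Pi\bar w\|=1$ and
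\[
a_{k+1}/a_k\to\bar a:=\|S(T)\Pi\bar w\| .
\]
By \eqref{gap} and the choice of $T$, we have $\max\{3,K_0r_2^T\}\le\bar a<K_1$. For $0\le s\le T$ it follows that
\[
\|S(s)\bar w\|\le C_1\bar a+C_1K_0r_2^T\le2C_1\bar a .
\]
Lemma \ref{linear} then gives
\[
\limsup\ \sup_{[kT,(k+1)T]}\|w\|/a_k\le C_0(2C_1C_*\bar a+1)<K_0\bar a .
\]
Thus $(H_{k+1})$ holds far along the subsequence, a contradiction.

\emph{Step 2. Distance from the translates.} Let $z_s=(0,b_\kappa(\cdot-se_z)-b_\kappa)$. Since $b_\kappa\in H^1$, we have $z_s=-s(0,\partial_zb_\kappa)+o(s)$ in $X$. Also, $\|z_s\|\to0$ forces $s\to0$. By Lemma \ref{split}, $\|\Pi z_s\|=o(\|z_s\|)$ as $\|z_s\|\to0$. Decrease $\varepsilon_1$ so that $\varepsilon_1\le1/2$ and
\[
\|\Pi z_s\|\le\frac{\|z_s\|}{2(K_0+1)}\qquad\text{whenever }\|z_s\|\le(K_0+1)K_1\varepsilon_1 .
\]
Let $\delta\le\delta_0:=\varepsilon_1$. By Step 1 there is a first $k$ with $a_k>\varepsilon_1$. It satisfies $(H_k)$, $a_k\le K_1\varepsilon_1$ and $kT\le C\log(1/\delta)$.

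Fix $s\in\R$. If $\|w(kT)-z_s\|\le a_k$, then $\|z_s\|\le(K_0+1)a_k$. Hence $\|\Pi z_s\|\le a_k/2$, and so $\|\Pi(w(kT)-z_s)\|\ge a_k/2$. In every case, therefore, $\|w(kT)-z_s\|\ge a_k/(2\|\Pi\|)$. Taking the infimum over $s$ proves the theorem with $\varepsilon_0=\varepsilon_1/(2\|\Pi\|)$.
\end{proof}

\end{document}
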